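\documentclass{article}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{co}{Corollary}[section]
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill\rule{2.1mm}{2.1mm}\medskip}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\CP}{\mathbb{C}P}

\begin{document}
\title{{\bf Uniqueness of minimal Lagrangians in K\"ahler-Einstein manifolds with negative first Chern class and in the projective plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A minimal Lagrangian in a compact K\"ahler-Einstein manifold with negative first Chern class is known to be isolated. By deforming through Lagrangians with prescribed mean curvature, we prove that it is the only minimal Lagrangian in its whole Hamiltonian isotopy class. This needs no further hypothesis in complex dimension at most three, and holds for unobstructed Lagrangians in every dimension. We also prove that a closed orientable embedded minimal Lagrangian in $\CP^2$ is a Clifford torus.
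\end{abstract}

\section{Introduction}

Let $(X,g,J,\omega)$ be a compact K\"ahler manifold of complex dimension $n$ with Ricci form $-\omega$, where $\omega=g(J\cdot,\cdot)$. Unless stated otherwise, Lagrangians are closed, connected and embedded. The curvature $F$ of the line bundle $E=(\Lambda^n_{\mathbb C}TX)^{\otimes 2}$ satisfies $iF=-2\omega$. Along a Lagrangian $L$, any orthonormal frame $e_1,\dots,e_n$ gives the same unit section $\sigma_L=(e_1\wedge\dots\wedge e_n)^{\otimes2}$ of $E$. The full symmetry of the second fundamental form implies
\begin{equation}\label{conn}
\nabla\sigma_L=2i\alpha\otimes\sigma_L,\qquad \alpha(v)=g(H,Jv),
\end{equation}
where $H$ is the mean curvature vector.

\begin{de}
A phase of $L$ is a function $\theta:L\to\mathbb R$ with $d\theta=\alpha$. Thus $L$ is minimal exactly when $0$ is a phase.
\end{de}

Write $\omega(u)$ for the symplectic area of a map $u$ from a surface, and $\mu(u)$ for the Maslov index of a disc.

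\begin{prop}\label{maslov}
If $L$ has a phase, then $\pi\mu(u)=-\omega(u)$ for each disc $u$ with boundary on $L$. For each sphere $u$ we have $2\pi c_1(u)=-\omega(u)$.
\end{prop}
\pf In a unitary trivialization of $u^*E$, write $\nabla=d+ia$, and $\sigma_L=e^{i\psi}$ along the boundary. Then $da=2u^*\omega$, and $d\psi+a=2d\theta$ by (\ref{conn}). So $2\pi\mu(u)=\oint d\psi=-2\omega(u)$. The second claim is the Chern-Weil formula.
\eop

This formula is due to Cieliebak and Goldstein \cite{CG}. For $n=1$ it is the Gauss-Bonnet theorem, which also shows that two distinct closed geodesics on a hyperbolic surface are never isotopic. The problem we address is whether such uniqueness survives in higher dimension: {\it can two distinct minimal Lagrangians in $X$ be Hamiltonian isotopic?}

The known results are local or special. Oh \cite{O} showed that minimal Lagrangians in $X$ are strictly stable, hence isolated. Lotay and Pacini \cite{LP} proved persistence and local uniqueness in a wider class and discussed the global question. Schoen \cite{Sc} and Lee \cite{Le} obtained global results in products of hyperbolic surfaces. In Calabi-Yau manifolds there is the Floer-theoretic uniqueness theorem of Thomas and Yau \cite{TY} (see also \cite{IJS}), whose strategy we follow. The expectation that it has an analogue for negative first Chern class is not ours; as far as we remember it goes back to Joyce. We know of no proof in the literature.

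In \cite{R}, Ruan constructed minimal Lagrangian vanishing tori in degenerating K\"ahler-Einstein manifolds. His idea is to relax the minimal equation and move through Lagrangians whose mean curvature is only partly prescribed. Negative Ricci curvature ties the mean curvature to the symplectic flux with a definite sign (propositions 2.1 and 4.1 of \cite{R}), and this singles out one minimal torus among the fibres of an H-minimal fibration. We use an integrated form of his variation formula, and we too relax the minimal equation. Given two minimal Lagrangians, we move one of them into general position while allowing it mean curvature only far from the other. We then integrate the relation between mean curvature and area over holomorphic strips. The outcome is our main result.

\medskip\noindent
{\bf Theorem \ref{main}} {\it Let $L$ and $M$ be Hamiltonian isotopic minimal Lagrangians in $X$. Then $L=M$, provided that one of the following holds.
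\begin{enumerate}
\item[(i)] $n\le3$.
\item[(ii)] Some $\omega$-compatible almost complex structure has no non-constant holomorphic sphere and no non-constant holomorphic disc with boundary on $L$. (This is the case if $\omega$ vanishes on $\pi_2(X,L)$.)
\item[(iii)] $L$ is oriented, relatively spin and unobstructed in the sense of \cite{FOOO}.
\end{enumerate}}

So the problem is settled completely for surfaces and threefolds. In higher dimension it is settled under an unobstructedness hypothesis of the kind used by Thomas and Yau. We do not know whether a hypothesis is needed when $n\ge4$.

When the first Chern class is positive, uniqueness can hold at best up to isometry. The basic question here is the Lagrangian version of Lawson's conjecture, which asks whether the Clifford torus is the only embedded minimal Lagrangian torus in $\CP^2$. Immersed ones are abundant \cite{CM,H}, and Urbano \cite{U} characterized the Clifford torus by Hamiltonian stability.

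\medskip\noindent
{\bf Theorem \ref{lawson}} {\it A closed connected orientable embedded minimal Lagrangian in $\CP^2$ is congruent to the Clifford torus.}
\medskip

We deduce this from a sharp bound for the shortest Reeb chord of a minimal Legendrian surface (theorem \ref{chord}). The proof is a two-point maximum principle in the spirit of Brendle \cite{Br}. We have a recollection, which we could not verify, that theorem \ref{lawson} was announced earlier in 2026 by Luo, Ma and Yin, also by a two-point method. If so, the priority for that statement is theirs. Theorem \ref{main} does not depend on it.

Section 2 treats deformations with prescribed phase. Section 3 computes the index of holomorphic strips and proves theorem \ref{main}. Section 4 concerns $\CP^2$ and can be read on its own.

\section{Deformation of minimal Lagrangians with prescribed phase}

Let $M\subset X$ be a minimal Lagrangian. By Weinstein's theorem we identify a neighborhood of $M$ with a neighborhood of the zero section of $T^*M$, so that $\omega=\sum dx_j\wedge dy_j$. We may assume that along $M$ the fibre direction of a covector $\beta$ is $J\beta^\sharp$. For a $C^2$-small function $f$ on $M$, let $M_f$ be the graph of $df$. It is Hamiltonian isotopic to $M$, and we parametrize it by $M$.

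\begin{prop}\label{theta}
$M_f$ has a phase $\Theta(f)$, whose value at each point is a smooth function of the $2$-jet of $f$ there. We have $\Theta(0)=0$, and the linearization of $\Theta$ at $0$ is $-(d^*d+1)$.
\end{prop}
\pf Put $c(r,x)=(x,r\,df(x))$ for $0\le r\le1$. Then $c^*\omega=-dr\wedge df$. Extend $\sigma_M$ to a unit section $\sigma$ of $c^*E$ by parallel transport in $r$, and write $\nabla\sigma=ia\otimes\sigma$. The form $a$ has no $dr$ component, and it vanishes at $r=0$ because $M$ is minimal. Since $da=2c^*\omega$, we get $a=-2r\,df$.

At $r=1$ write $\sigma_{M_f}=e^{2i\varphi_f}\sigma$ with $\varphi_f$ small. It depends smoothly on the $2$-jet of $f$. By (\ref{conn}), $\Theta(f)=\varphi_f-f$ is a phase of $M_f$. The variation field of $c$ at $r=0$ is $J\nabla f$, so
\[
\frac{d}{dr}\Big|_{r=0}\varphi_{rf}=\sum_j g\big(\nabla_{e_j}(J\nabla f),Je_j\big)=-d^*df .
\]
\eop

\noindent{\bf Remark:} This is an integrated form of Ruan's variation formula for the mean curvature form. The term $1$ comes from the negative Ricci curvature and makes the linearization invertible. We write $G=(d^*d+1)^{-1}$.

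\begin{lm}\label{runge}
Let $B\subset M$ be open and non-empty, and let $x\in M\setminus\bar B$. Then $h\mapsto d(Gh)(x)$ maps $C_c^\infty(B)$ onto $T_x^*M$.
\end{lm}
\pf Suppose that $v\in T_xM$ annihilates the image. Since $G$ is self-adjoint, the distribution $w=G(\partial_v\delta_x)$ vanishes on $B$. It solves $(d^*d+1)w=0$ on the connected manifold $M\setminus\{x\}$. By unique continuation \cite{Ar}, it is supported at $x$. If $w\neq0$, then $(d^*d+1)w$ has order at least two, whereas $\partial_v\delta_x$ has order at most one. Hence $w=0$ and $v=0$.
\eop

\begin{prop}\label{position}
Let $L$ be a Lagrangian different from $M$. Then $M$ is Hamiltonian isotopic to a Lagrangian $L'$ which is transverse to $L$ and has a phase vanishing at every point of $L\cap L'$.
\end{prop}
\pf Both are closed connected $n$-manifolds, so $M\not\subset L$. Choose a ball $B\subset M$ whose closure misses $L$. By lemma \ref{runge} and compactness, there is a finite dimensional space $V\subset C^\infty_c(B)$ such that $h\mapsto d(Gh)(x)$ maps $V$ onto $T_x^*M$ for every $x\in L\cap M$.

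Apply the inverse function theorem to $\Theta:C^{3,\gamma}(M)\to C^{1,\gamma}(M)$. For small $h\in V$ we obtain a small solution $f_h$ of $\Theta(f_h)=h$, depending smoothly on $h$, with derivative $-G$ at $h=0$. The equation is elliptic, so $f_h$ is smooth. The $C^1$ map
\[
\Psi(x,h)=(x,df_h(x))\in X
\]
is a submersion at $(x,0)$ for all $x\in L\cap M$.

When $h$ is small, $\Psi(x,h)\in L$ forces $x$ to be close to $L\cap M$. Then $x\notin B$, and $\Psi$ is a submersion at $(x,h)$. So $\Psi^{-1}(L)$ is a $C^1$ manifold of dimension $\dim V$. By Sard's theorem, its projection to $V$ has arbitrarily small regular values $h$. For such $h$, the Lagrangian $L'=M_{f_h}$ is transverse to $L$. Its phase $h$ vanishes outside $B$, in particular on $L\cap L'$.
\eop

\section{Holomorphic strips and uniqueness in the Hamiltonian class}

Let $L$ and $L'$ be transverse Lagrangians. At $p\in L\cap L'$ there are an orthonormal basis $e_j$ of $T_pL$ and angles $a_j\in(0,\pi)$ such that the vectors $e^{ia_j}e_j$ span $T_pL'$. Put
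\[
A(p)=a_1+\dots+a_n\in(0,n\pi).
\]
A {\bf strip} from $p$ to $q$ is a map $u:\mathbb R\times[0,1]\to X$ with $u(s,0)\in L$ and $u(s,1)\in L'$, which tends to $p$ as $s\to-\infty$ and to $q$ as $s\to+\infty$. Let $\ind(u)$ be the Fredholm index of the associated Cauchy-Riemann operator. The index and the area depend only on the homotopy class of $u$. In particular they do not depend on the choice of a compatible almost complex structure.

\begin{prop}\label{index}
If $L$ is minimal and $L'$ has a phase $\theta$, then every strip from $p$ to $q$ satisfies
\[
\pi\ind(u)=A(q)-A(p)-\theta(q)+\theta(p)-\omega(u).
\]
\end{prop}
\pf Choose a unitary trivialization of $u^*TX$ over $[-\infty,\infty]\times[0,1]$ which is constant along each of the two ends. Write $\sigma_L=e^{i\psi_0(s)}$ along $t=0$ and $\sigma_{L'}=e^{i\psi_1(s)}$ along $t=1$. Let $[\psi]$ denote $\psi(+\infty)-\psi(-\infty)$. Floer's index theorem \cite{Fl}, written in terms of angles (see \cite{Se,IJS}), states that
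\[
2\pi\ind(u)=2A(q)-2A(p)+[\psi_0]-[\psi_1].
\]
Let $d+ia$ be the connection of $u^*E$. By (\ref{conn}),
\[
[\psi_0]=-\int_{t=0}a,\qquad [\psi_1]=2\theta(q)-2\theta(p)-\int_{t=1}a .
\]
Stokes' theorem gives $\int_{t=0}a-\int_{t=1}a=2\omega(u)$, and the formula follows.
\eop

\begin{co}\label{small}
Suppose that $L$ is minimal and that $L'$ has a phase vanishing on $L\cap L'$. Then every strip with $\omega(u)\ge0$ has $\ind(u)<n$.
\eop
\end{co}

We now show that a Hamiltonian isotopy from $L$ to $L'$ is incompatible with this bound.

\begin{lm}\label{nodisc}
If $n\le3$ and $L$ is minimal, then $L$ satisfies condition (ii) of theorem \ref{main}.
\end{lm}
\pf For a generic compatible almost complex structure, the somewhere injective spheres and discs, modulo reparametrization, form manifolds of dimensions $2n+2c_1-6$ and $n+\mu-3$ respectively \cite{MS,La}. Such curves have positive area, so $c_1\le-1$ and $\mu\le-1$ by proposition \ref{maslov}. Both dimensions are negative, and there are no such curves. Every non-constant sphere covers a somewhere injective one. By Lazzarini's theorem \cite{La}, the existence of a non-constant disc implies that of a somewhere injective one.
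\eop

The next proposition is proved by Gromov's deformation argument \cite{Gr}. The use of strips through a prescribed point is due to Barraud and Cornea \cite{BC}.

\begin{prop}\label{strip}
Suppose that $L$ satisfies condition (ii). Let $L'$ be transverse to $L$ and Hamiltonian isotopic to it. Then there is a strip $v$ with $\omega(v)>0$ and $\ind(v)\ge n$.
\end{prop}
\pf Choose a Hamiltonian $K_t$, $0\le t\le1$, whose flow $\phi_t$ satisfies $\phi_1(L')=L$. Put $E_0=\int_0^1(\max K_t-\min K_t)\,dt$. Let $I$ be the almost complex structure given by (ii). By Gromov compactness, $I$ has a contractible $C^\infty$-neighborhood $\mathcal U$ among compatible structures, no member of which has a non-constant sphere, or a non-constant disc on $L$, of area at most $E_0$.

For a path $I_t$ in $\mathcal U$, consider the finite energy solutions of
\begin{equation}\label{floer}
\partial_su+I_t(\partial_tu-X_{K_t})=0,\qquad u(s,0),\,u(s,1)\in L .
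\end{equation}
The map $v(s,t)=\phi_t^{-1}u(s,t)$ is a strip for $(L,L')$. It is holomorphic for $\phi_t^*I_t$, and $\omega(v)$ is the energy of $u$. We fix a generic path $I_t$. The non-constant holomorphic strips then form countably many smooth manifolds, of dimension $\ind(v)$ near $v$ \cite{FHS,O2}.

We claim that every $x\in L\setminus L'$ equals $v(0,0)$ for one of these strips. Take functions $\beta_R:\mathbb R\to[0,1]$, depending smoothly on $R\ge0$, with the following properties. Each is supported in $[-R-1,R+1]$ and monotone on each half-line. Moreover $\beta_0=0$, and $\beta_R=1$ on $[-R,R]$ when $R\ge1$. Take also a smooth family $I_{R,s,t}\in\mathcal U$ which equals $I$ if $R=0$ or $|s|\ge R+1$, and equals $I_t$ if $R\ge1$ and $|s|\le R$.

Regard $\mathbb R\times[0,1]$ as the closed disc minus two boundary points. Let $\mathcal M$ be the set of pairs $(R,u)$ in which $u$ is a disc with boundary on $L$, trivial in $\pi_2(X,L)$, and
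\[
\partial_su+I_{R,s,t}\big(\partial_tu-\beta_R(s)X_{K_t}\big)=0,\qquad u(0,0)=x .
\]
By Stokes' theorem these maps have energy at most $E_0$. The choice of $\mathcal U$ rules out bubbling, so they satisfy uniform bounds on compact subsets of the strip. The part of $\mathcal M$ over a bounded interval of $R$ is compact, for the same reason.

The set $\mathcal M$ is the zero set of a Fredholm section of index one. Over $R=0$ it consists of the constant map alone, which is a regular solution. If $\mathcal M$ were compact, a small perturbation of the section away from $R=0$ would give a compact one-manifold with exactly one boundary point. Hence $\mathcal M$ contains a sequence with $R\to\infty$. A subsequence converges locally to a finite energy solution of (\ref{floer}) with $u(0,0)=x$. The corresponding strip is not constant, because $x\notin L'$. This proves the claim.

By Sard's theorem, countably many manifolds of dimension less than $n$ cannot cover $L\setminus L'$ under $v\mapsto v(0,0)$. So some non-constant holomorphic strip has index at least $n$.
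\eop

For condition (iii) we use the Fukaya category over the Novikov field $\mathbb K$, with formal variable $T$. It is constructed in \cite{FOOO} and in sections 3 and 15 of \cite{F}. We need only the following two facts about transverse, oriented, relatively spin Lagrangians $L$ and $L'$.

\begin{enumerate}
\item[(F1)] The morphisms from $L$ to itself are the differential forms on $L$ with coefficients in $\mathbb K$, and the unit is the constant function $1$. The same holds for $L'$. The morphisms between $L$ and $L'$ are spanned by $L\cap L'$. Apart from the de Rham differential, each operation $m_k$ is a sum over classes of stable holomorphic polygons. Each term is $T^{\rm area}$ times the operator which pulls the input forms back to the moduli space and pushes them forward by the output marked point. If the output lies on $L$ and the moduli space has virtual dimension $d$, this term is a form of degree
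\[
n-d+(\mbox{sum of the degrees of the input forms}).
\]
\item[(F2)] A bounding cochain on $L$ is an odd form $b$, with coefficients of positive valuation, such that $\sum_k m_k(b,\dots,b)=0$. One calls $L$ unobstructed if it has one. If $L'$ is Hamiltonian isotopic to $L$, then $L'$ has a bounding cochain $b'$ for which $(L,b)$ and $(L',b')$ are isomorphic over $\mathbb K$.
\end{enumerate}

Let $\tilde m_k$ be the operations obtained by inserting $b$ and $b'$ in all possible ways. An isomorphism provides morphisms $\xi,\eta$ between $L$ and $L'$, and a form $\zeta$ on $L$, with
\begin{equation}\label{unit}
\tilde m_2(\xi,\eta)=1+\tilde m_1(\zeta).
\end{equation}

\begin{prop}\label{fukaya}
Under the hypotheses of corollary \ref{small}, equation (\ref{unit}) has no solution, whatever $b$ and $b'$ are.
\end{prop}
\pf Every component of $b$ or $b'$ has degree at least one.

A term of $\tilde m_2(\xi,\eta)$ comes from polygons with two corners, one output on $L$, and $k$ inputs from $b$ or $b'$. Their class is that of a strip $u$ with $\omega(u)\ge0$. The virtual dimension is $\ind(u)-1+k+1$. By (F1) the term has degree at least $n-\ind(u)$, which is positive by corollary \ref{small}.

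A term of $\tilde m_1(\zeta)$ other than $d\zeta$ comes from discs on $L$ with $k+2$ marked points, $k$ of which carry $b$. Their area is non-negative, so $\mu\le0$ by proposition \ref{maslov}. The virtual dimension is $n+\mu-3+k+2$. Hence the term has degree at least $1-\mu\ge1$.

The degree zero part of (\ref{unit}) therefore reads $0=1$.
\eop

\begin{theorem}\label{main}
Let $L$ and $M$ be Hamiltonian isotopic minimal Lagrangians in $X$. If one of the conditions (i), (ii), (iii) of the introduction holds, then $L=M$.
\end{theorem}
\pf Suppose that $L\ne M$, and take $L'$ from proposition \ref{position}. It is Hamiltonian isotopic to $L$, and corollary \ref{small} applies to the pair $(L,L')$. Under (ii) this contradicts proposition \ref{strip}. Condition (i) implies (ii) by lemma \ref{nodisc}. Under (iii), fact (F2) gives a solution of (\ref{unit}), contrary to proposition \ref{fukaya}.
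\eop

\noindent{\bf Remark:} The last argument proves more. Two distinct minimal Lagrangians never support isomorphic objects of the Fukaya category, even if they are not Hamiltonian isotopic.

\medskip
In particular, for $n\le3$ the vanishing torus of theorem 4.2 in \cite{R} is the only minimal Lagrangian in its Hamiltonian isotopy class. Here are two further consequences. The second extends the uniqueness of minimal Lagrangian diffeomorphisms of hyperbolic surfaces \cite{Sc} to every dimension, within a Hamiltonian class.

\begin{co}
(1) Let $n\le3$, and let $c,c'$ be anti-holomorphic involutions of $X$. If a component of the fixed locus of $c$ is Hamiltonian isotopic to a component of the fixed locus of $c'$, then $c=c'$.

(2) Let $X'$ satisfy the same assumptions as $X$, and suppose that $\omega$ vanishes on $\pi_2(X)$. Then each Hamiltonian isotopy class of symplectomorphisms $X\to X'$ contains at most one map with minimal graph.
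\end{co}
\pf (1) The K\"ahler-Einstein metric is unique, so $c$ and $c'$ are isometries. Their fixed components are totally geodesic Lagrangians, and the two given components coincide by theorem \ref{main}. The holomorphic isometry $cc'$ fixes this Lagrangian pointwise. Its differential there is the identity, so $cc'={\rm id}$.

(2) Reverse the complex structure of $X'$. The graphs are then Lagrangian in the K\"ahler-Einstein manifold $X\times\bar X'$. A graph $\Gamma$ is a retract of the product, so every class in $\pi_2(X\times\bar X',\Gamma)$ comes from a sphere and has area zero. Thus (ii) holds.
\eop

\section{Minimal Lagrangian tori in the projective plane}

Give $\CP^2$ the metric for which $S^5\to\CP^2$ is a Riemannian submersion. The Clifford torus $|z_0|=|z_1|=|z_2|$ is the minimal fibre of the toric fibration. We will compare an arbitrary minimal Lagrangian with this toric model through a one-parameter family of barriers.

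Write $\langle z,w\rangle=\sum z_j\bar w_j$. Let $\Lambda$ be a closed connected immersed minimal Legendrian surface in $S^5$, and denote its points by their position vectors. For an orthonormal frame $e_1,e_2$ at $x$, the vectors $x,e_1,e_2$ form a unitary basis of $\mathbb C^3$. By minimality, their determinant is locally constant up to sign. So we may orient $\Lambda$ and apply a unitary map to arrange that
\begin{equation}\label{det}
\det(x,e_1,e_2)=1
\end{equation}
for all oriented orthonormal frames. A geodesic of $\Lambda$ with velocity $v$ satisfies
\begin{equation}\label{geo}
x''=-|v|^2x+iC(v,v).
\end{equation}
Here $C(v,v)$ is tangent to $\Lambda$, and the cubic form $\langle C(u,v),w\rangle$ is real, symmetric and trace-free. We study the function
\[
h:\Lambda\times\Lambda\to\mathbb C,\qquad h(x,y)=\langle y,x\rangle .
\]

\begin{lm}\label{two}
Let $\nu$ be a unit complex number and $\tau=i\nu$. Suppose that $(x,y)$ is a critical point of $\re(\bar\nu h)$ at which $s=\sqrt{1-|h|^2}>0$. Then there are two geodesics of $\Lambda\times\Lambda$ through $(x,y)$, along which the derivatives of $h$ satisfy
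\[
h_1'=2s\tau,\qquad h_2'=0,\qquad \re\big(\bar\nu(h_1''+h_2'')\big)=-2\re(\bar\nu h)-2\re(\nu^3).
\]
\end{lm}
\pf At the critical point, $\langle y,a\rangle$ and $\langle b,x\rangle$ are real multiples of $\tau$ for all $a\in T_x\Lambda$ and $b\in T_y\Lambda$. We can therefore choose oriented orthonormal frames $e_1,e_2$ at $x$ and $f_1,f_2$ at $y$ such that
\[
y=hx+s\tau e_1,\qquad x=\bar hy+s\bar\tau f_1 .
\]
It follows that $f_1=s\tau x+\nu^2\bar he_1$. The vector $f_2$ is orthogonal to $x$ and $y$, so $f_2=\lambda_2e_2$ for some $\lambda_2\in\mathbb C$. By (\ref{det}),
\[
1=\det(y,f_1,f_2)=\lambda_2(\nu^2|h|^2-s^2\tau^2)=\lambda_2\nu^2 ,
\]
and so $\lambda_2=\bar\nu^2$.

Take the geodesics with velocities $(e_1,f_1)$ and $(e_2,-f_2)$. The first derivatives are as stated. When we add the second derivatives using (\ref{geo}), the terms containing $C$ cancel because $C$ is trace-free. What remains is
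\[
h_1''+h_2''=-4h+2\langle f_1,e_1\rangle-2\langle f_2,e_2\rangle=-4h+2\nu^2\bar h-2\bar\nu^2 .
\]
Multiply by $\bar\nu$ and take the real part.
\eop

For the Legendrian lift of the Clifford torus, the image of $h$ is bounded by the deltoid
\[
\delta(t)=\tfrac13(2e^{it}+e^{-2it}).
\]
Consider its arc $0\le t\le2\pi/3$, and put
\[
S=\sin(3t/2),\qquad \tau=-e^{-it/2},\qquad \nu=ie^{-it/2}.
\]
Then $\tau=i\nu$, and direct computation gives
\begin{equation}\label{deltoid}
\delta'=\tfrac43S\tau,\quad \tau'=\tfrac12\nu,\quad \re(\bar\nu\delta)=\tfrac13S,\quad \re(\nu^3)=-S,\quad |\delta|^2=1-\tfrac89S^2 .
\end{equation}
In particular $\arg\delta$ is strictly increasing, and $\nu$ is the normal pointing away from the origin. Let $\Sigma$ be the closed sector $0\le\arg w\le2\pi/3$. Each non-zero $w\in\Sigma$ can be written uniquely as $\lambda(w)\delta(t)$ with $\lambda(w)>0$. With $\lambda(0)=0$, the function $\lambda$ is continuous on $\Sigma$.

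\begin{prop}\label{barrier}
Suppose that $\Lambda\cap e^{i\varphi}\Lambda=\emptyset$ for $0<\varphi<2\pi/3$. Then $\lambda(h)\le1$ wherever $h\in\Sigma$.
\end{prop}
\pf Suppose that the maximum $\lambda$ of $\lambda(h)$ on $h^{-1}(\Sigma)$ exceeds $1$. Let it be attained at $(x,y)$, where $h=h_0=\lambda\delta(t)$. On the two edges of $\Sigma$ we have $\lambda(h)=|h|\le1$. So $0<t<2\pi/3$ and $S>0$. The hypothesis gives $|h_0|<1$. Since $|\delta|\ge1/3$, it follows that $\lambda<3$.

By (\ref{deltoid}), the curve $\lambda\delta$ bends towards $\nu$ with curvature $\kappa=3/(8\lambda S)$. Near $(x,y)$ the values of $h$ lie on the other side of this curve, so
\[
\re\big(\bar\nu(h-h_0)\big)\le\tfrac12\kappa\,\big(\re(\bar\tau(h-h_0))\big)^2+o(|h-h_0|^2).
\]
Thus $\re(\bar\nu h)$ is critical at $(x,y)$, and $\re(\bar\nu h'')\le\kappa|h'|^2$ along every curve through this point. Adding this inequality over the two geodesics of lemma \ref{two} gives
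\[
2S-\tfrac23\lambda S\le4\kappa(1-|h_0|^2)=\frac{3}{2\lambda S}\Big(1-\lambda^2+\tfrac89\lambda^2S^2\Big).
\]
This rearranges to
\[
\frac{3(\lambda^2-1)}{2\lambda S}\le2(\lambda-1)S,
\]
so $S^2\ge3(\lambda+1)/(4\lambda)$. The right hand side exceeds $1$ because $\lambda<3$. This is a contradiction.
\eop

\begin{theorem}\label{chord}
Let $\Lambda$ be a closed connected immersed minimal Legendrian surface in $S^5$ with $\Lambda\cap e^{i\varphi}\Lambda=\emptyset$ for $0<\varphi<2\pi/3$. Then its image is a great sphere, or is congruent to the Legendrian lift of the Clifford torus.
\end{theorem}
\pf Fix $x\in\Lambda$, and let $c$ be the maximum of $\langle C(v,v),v\rangle$ over unit vectors at $x$. Since $C$ is trace-free, the Gauss equation gives the curvature $K=1-2c^2$ at $x$.

Suppose that $c>0$. Let $y(\epsilon)$ be the geodesic from $x$ with unit velocity $v$, where $\langle C(v,v),v\rangle=-c$. Differentiating (\ref{geo}) once more gives
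\[
h(x,y(\epsilon))=1-\tfrac12\epsilon^2+\tfrac i6c\,\epsilon^3+O(\epsilon^4).
\]
On the other hand,
\[
\delta(t)=1-t^2+\tfrac i3t^3+O(t^4).
\]
For small $\epsilon>0$ this value of $h$ lies in $\Sigma$. It has the same argument as $\delta(t)$ for $t=(c/2)^{1/3}\epsilon+o(\epsilon)$. Proposition \ref{barrier} says that $|h|\le|\delta(t)|$, whence $(c/2)^{2/3}\le1/2$. That is, $c^2\le1/2$.

Hence $K\ge0$ everywhere, and $\Lambda$ is a sphere or a flat torus. By the Codazzi equation, the cubic form is the real part of a holomorphic cubic differential. On a sphere it vanishes, and $\Lambda$ is totally geodesic. On a flat torus it is parallel, with $c^2=1/2$. In a suitable parallel frame, the equations for $(x,e_1,e_2)$ then have the same constant coefficients as those of the Clifford torus. So the two surfaces differ by a unitary map.
\eop

\begin{theorem}\label{lawson}
A closed connected orientable embedded minimal Lagrangian $L\subset\CP^2$ is congruent to the Clifford torus.
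\end{theorem}
\pf Orient $L$. Let $\tilde L$ be the set of points $x\in S^5$ over $L$ at which the horizontal lift of an oriented orthonormal frame of $L$ satisfies (\ref{det}). Replacing $x$ by $e^{i\varphi}x$ multiplies the determinant by $e^{3i\varphi}$. So $\tilde L\to L$ is a threefold cover, whose fibres are the orbits of the cube roots of unity. Here we use that $L$ is embedded.

Local horizontal lifts of $L$ are minimal Legendrian and have constant determinant. Hence $\tilde L$ is minimal Legendrian, and each of its components satisfies the hypothesis of theorem \ref{chord}. A great Legendrian sphere projects to $\mathbb RP^2$, which is not orientable. So $L$ is a Clifford torus.
\eop

In particular, none of the exotic monotone tori of \cite{V} is Hamiltonian isotopic to a minimal one. The argument does not classify the non-orientable embedded minimal Lagrangians, whose lifts may have Reeb chords of length $\pi/3$. We end with an area bound, whose proof uses the multiplicity inequality of Montiel and Urbano \cite{MU}.

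\begin{co}
A closed connected orientable immersed minimal Lagrangian $L$ in $\CP^2$ has area at least $4\pi^2/(3\sqrt3)$, with equality only for the Clifford torus.
\end{co}
\pf The Clifford torus has this area. By theorem \ref{lawson}, we may assume that some point $[x]\in\CP^2$ has $k\ge2$ preimages in $L$. The function $w=1-|\langle y,x\rangle|^2$ is well defined on $L$. With $\Delta=-d^*d$, equation (\ref{geo}) gives
\[
\Delta w=4-6w,\qquad |\nabla w|^2\le4w(1-w).
\]
So $\Delta\log w\ge-2$ away from the preimages of $[x]$. Each preimage contributes a point mass $4\pi$ to $\Delta\log w$. Integrating over $L$ gives
\[
{\rm Area}(L)\ge2\pi k\ge4\pi>\frac{4\pi^2}{3\sqrt3}.
\]
\eop

\end{document}
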